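# CASTELNUOVO-MUMFORD REGULARITY: RADICALS OF IDEALS OF REGULARITY THREE

Claude

*Autonomous unpublished manuscript*

## Introduction

Ravi [R] asked whether the regularity of $\sqrt I$ is always at most that of $I$. Chardin and D'Cruz [CD] showed that it is not: it can be of the order of $\operatorname{reg}(I)^2$ in $\mathbf P^3$ and of $\operatorname{reg}(I)^3$ in $\mathbf P^4$. They also found an irreducible surface whose regularity goes down, and whose depth goes up, when a line is embedded in it. Their use of monomial curves was continued in [CF]. The known upper bound for $\operatorname{reg}(\sqrt I)$, which Liang [L] derived from work of Hoa [H], is doubly exponential in the number of variables. Liang asks whether there is a bound in terms of $\operatorname{reg}(I)$ alone, and Peeva [P] asks for a singly exponential one.

We show that both questions have a negative answer, and that the doubly exponential bound has the right shape as soon as $\operatorname{reg}(I)\ge 3$. This holds for primary Cohen-Macaulay ideals which are generically double. It also holds for ideals that differ from a prime by one embedded linear space. The value three is optimal, since radicals of $2$-regular ideals are $2$-regular [EGHP].

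Two further results come out of the construction. There are complete intersections of quartics whose radicals need generators of doubly exponential degree. There are also primes whose regularity is doubly exponential in their *degree*. The counter-examples of McCullough and Peeva [MP] to the Eisenbud-Goto conjecture give singly exponential growth in the degree (see [CH] for a recent account).

The method is to place the syzygies of a matrix among the equations of a variety of small degree, and then to hide them by thickening the variety. The idea of realizing syzygies as equations of a non-normal variety comes from the Rees-like algebras of [MP]. Supporting a prescribed module on a linear space is also the idea of [U]. Our thickening is a doubling in the spirit of Ferrand [F], built on a ribbon [BE]. The matrices, constructed in the appendix, are a variation on those of Mayr-Meyer [MM], Bayer-Stillman [BS] and Yap [Y].

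## 1. Motivations and statements

The field $k$ is algebraically closed, of arbitrary characteristic. Polynomial rings are standard graded and ideals are homogeneous. We write $\operatorname{maxdeg}(I)$ for the largest degree of a minimal generator of $I$, so that $\operatorname{maxdeg}(I)\le\operatorname{reg}(I)$. The following is known.

**Theorem 1.1.** *Let $I$ be a proper ideal of a polynomial ring $S$ in $N$ variables.*

(1) [EGHP, 0.8] *If $\operatorname{reg}(I)\le2$, then $\operatorname{reg}(\sqrt I)\le 2$.*

(2) [L, §3] *If $I$ is generated in degrees at most $d$ and $\dim S/I=m\geq 1$, then $\operatorname{reg}(\sqrt I)\le d^{(N-1)2^{m-1}}$.*

This leaves the following questions.

Q1: Is $\operatorname{reg}(\sqrt I)$ bounded by a function of $\operatorname{reg}(I)$?

Q2: Is there a singly exponential bound in terms of $\operatorname{reg}(I)$ and $N$?

Q3: Is there such a bound if $S/I$ is Cohen-Macaulay, if $I$ is a complete intersection, or if $\sqrt I$ is prime and only embedded components are removed?

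In characteristic zero, a gap larger than any polynomial can be obtained by applying the theorem of Lazarsfeld recalled in [CD, 1.1] to set-theoretic equations of the primes of [MP]. The resulting bound on $\operatorname{reg}(I)$ is itself exponential in $N$, so this does not decide these questions. We answer "no" to all three.

Let $\mathfrak p\subset S$ be a prime. We call $I$ a *Cohen-Macaulay double* of $\mathfrak p$ if $\sqrt I=\mathfrak p$, $S/I$ is Cohen-Macaulay, and $(S/I)_{\mathfrak p}$ has length two. Such an $I$ is primary. We say that $J$ is *$\mathfrak p$ with an embedded linear space* if $J=\mathfrak p\cap\mathfrak q\ne\mathfrak p$, where $\mathfrak q$ is primary to an ideal generated by variables and containing $\mathfrak p$.

**Theorem 1.2.** *There is an absolute constant $\kappa$ with the following property. For all $d\ge3$ and $r\ge1$, there are ideals $I$, $J$ and a prime $\mathfrak p$ in a polynomial ring in at most $\kappa r$ variables such that*

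(1) *$I$ is a Cohen-Macaulay double of $\mathfrak p$, and $\operatorname{reg}(I)=d$;*

(2) *$J$ is $\mathfrak p$ with an embedded linear space, and $\operatorname{reg}(J)=d$;*

(3) *$\operatorname{maxdeg}(\mathfrak p)>(d-1)^{3^r}$ and $\deg\mathfrak p\le\kappa(d-2)r$.*

Let $\rho(N,d)$ be the largest regularity of the radical of an ideal of regularity at most $d$ in $N$ variables. Adding variables does not change regularity, so Theorems 1.1 and 1.2 give:

**Corollary 1.3.** *One has $\rho(N,2)\le2$, while for $d\ge3$ and $N\ge\kappa$,*
$$(d-1)^{3^{\lfloor N/\kappa\rfloor}}<\rho(N,d)\le d^{(N-1)2^{N-2}}.$$
*Thus $\rho(N,d)=d^{2^{\Theta(N)}}$, uniformly in $d\ge3$. Moreover, for every $e\ge\kappa$ there is a prime of degree at most $e$ and regularity greater than $2^{3^{\lfloor e/\kappa\rfloor}}$.*

When the regularity of $I$ is large compared with the number of variables, as in [CD], far fewer variables are needed.

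**Theorem 1.4.** *For each $r\ge1$ there is an integer $m_r$ with the following property. For every $\delta\ge1$, there is a prime $\mathfrak p$ in $3r+6$ variables with $\operatorname{maxdeg}(\mathfrak p)>(\delta+1)^{3^r}$, together with*

(1) *a Cohen-Macaulay double $I$ of $\mathfrak p$ with $\operatorname{reg}(I)\le2(\delta+m_r)+1$;*

(2) *an ideal $J$, which is $\mathfrak p$ with an embedded linear space, with $\operatorname{reg}(J)\le\delta+m_r+1$.*

**Theorem 1.5.** *There is an absolute constant $\kappa'$ such that, for every $r\ge1$, some complete intersection $\mathfrak c$ of quartics in at most $\kappa'r$ variables satisfies $\operatorname{maxdeg}(\sqrt{\mathfrak c})\ge2^{3^r}$. Note that $\operatorname{reg}(\mathfrak c)\le3\kappa'r+1$.*

**Remark 1.6.** We do not determine the constant in the top exponent. For $N\ge9$ the results above give
$$3^{\lfloor N/3\rfloor-2}\le\limsup_{d\to\infty}\ \log_d\rho(N,d)\le(N-1)2^{N-2}.$$
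By Theorem 2.6 below, an upper bound for radicals in $n+4$ variables is also one for the syzygies of matrices of fixed size in $n$ variables. Closing the gap therefore involves the classical problem on degrees of syzygies. There the best lower bound we know of in the literature is Yap's [Y], with an exponent of order $2^{n/2}$. The appendix obtains an exponent of order $3^{n/3}$.

## 2. Examples built on curves

For finite sets of points the regularity cannot increase on passing to the radical [R]. For curves, Q1 already has a negative answer.

**Example 2.1.** Let $m\ge2$. Let $\mathfrak b\subset S:=k[y_0,y_1,w,z_0,\dots,z_m]$ be the ideal of the monomial curve
$$y_0=1,\quad y_1=t,\quad w=t^m,\quad z_i=t^{2m+i}.$$
Set $\mathfrak q:=(w^2,z_0,\dots,z_m)$ and $I:=\mathfrak b\cap\mathfrak q$. Then $S/I$ is Cohen-Macaulay, $\operatorname{reg}(I)\le3$, and $\operatorname{reg}(\sqrt I)=m+1$.

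Indeed, $\mathfrak q/I$ is the image of $\mathfrak q$ in $S/\mathfrak b$. In degree $i\ge1$ this image is spanned by the $t^j$ with $2m\le j\le3mi$. This is immediate for $i=1,2$, and follows by induction on multiplying by $y_0$ and $z_m$. Hence
$$\mathfrak q/I\simeq\bigoplus_iH^0(\mathbf P^1,\mathcal O(3mi-2m)),$$
which is Cohen-Macaulay of dimension two and regularity two. The ring $S/\mathfrak q$ is Cohen-Macaulay of dimension two and regularity one. This proves the claims on $I$.

Now $\sqrt I=\mathfrak b\cap(w,z_0,\dots,z_m)$. So $\sqrt I/I$ is identified with the set of elements of $wk[y_0,y_1]\subset S/\mathfrak q$ whose value on the curve is divisible by $t^{2m}$. It is thus isomorphic to $k[y_0,y_1](-m-1)$, with generator $y_1^mw-y_0^mz_0$. Therefore $\operatorname{reg}(\sqrt I)=m+1$. $\square$

We now turn to the general construction. Let $R:=k[x_1,\dots,x_n]$ and $\delta\ge1$. We assume that $n\ge3$, or that $n=2$ and $\delta=1$. If $\phi$ is a matrix of forms of degree $\delta$ with non-zero kernel, $\operatorname{syz}(\phi)$ denotes the largest degree of the entries of a minimal homogeneous generator of $\ker\phi$.

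For a graded vector space $V$, put $V[x]:=V\otimes_kR$. We call the degree in $V$ the *weight*, and keep the word degree for the total degree. Let $V,V'$ be finitely generated graded modules over a polynomial ring $T$. An exact sequence of $T[x]$-modules
$$0\to V[x](-\delta)\to V'[x]\to Q\to0$$
gives
$$\begin{aligned}\operatorname{reg}Q&\le\max\{\operatorname{reg}V',\ \operatorname{reg}V+\delta-1\},\\ \operatorname{depth}Q&\ge n+\min\{\operatorname{depth}V',\ \operatorname{depth}V-1\}.\end{aligned}\tag{2.1}$$
If moreover $\dim V'_i-\dim V_{i-\delta}$ is a constant $e>0$ for $i\gg0$, the Hilbert series shows that
$$\dim Q=n+1,\qquad\deg Q=e.\tag{2.2}$$

We also use the following standard fact. Let $\mathcal N$ and $\mathcal H$ be line bundles on a projective Cohen-Macaulay curve, with $\mathcal H$ ample. Then $\bigoplus_iH^0(\mathcal N\mathcal H^i)$ has depth two, and its second local cohomology module is $\bigoplus_iH^1(\mathcal N\mathcal H^i)$.

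Let $C$ be a smooth irreducible projective curve, with line bundles $\mathcal H$ and $\mathcal D$ of positive degree. Put
$$E:=\bigoplus_iH^0(\mathcal H^i),\qquad G:=\bigoplus_iH^0(\mathcal H^i\mathcal D^{-1}).$$
An element $f\in H^0(\mathcal D)\otimes R_\delta$ has at each $p\in C$ a value $f(p)\in R_\delta$, once $\mathcal D$ is trivialized at $p$. It defines an ideal $fG[x]$ of $E[x]$.

**Lemma 2.2.** *Let $f_0\in H^0(\mathcal D)\otimes R_\delta$ and $0\ne\sigma\in H^0(\mathcal D)$. Assume that $f_0(p)\ne0$ at every zero $p$ of $\sigma$. If $F\in R_\delta$ is general and $f:=f_0+\sigma F$, then $fG[x]$ is prime.*

*Proof.* The forms $-f_0(p)/\sigma(p)$, for $\sigma(p)\ne0$, make up a set of dimension at most one in $R_\delta$. So for general $F$ we have $f(p)\ne0$ for all $p\in C$. We may also assume that $f(p_0)$ is irreducible for one point $p_0$ with $\sigma(p_0)\neq0$.

By Gauss's lemma over $\mathcal O_{C,p_0}$, the form $f$ is irreducible over $K:=k(C)$. Rational trivializations of $\mathcal H$ and $\mathcal D$ embed $E[x]$ in $K[\tau][x]$. Gauss's lemma over each $\mathcal O_{C,p}$ shows that $fG[x]=E[x]\cap fK[\tau][x]$, and this ideal is prime. $\square$

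**Proposition 2.3.** *Assume that $B:=E[x]/fG[x]$ is a domain, with $f\ne 0$. Let $T$ be a polynomial ring and $T\to E$ a graded map with image $E'$. Assume that for some $m\ge1$,*
$$E'_i=E_i\ \ (i>m),\qquad G_i=0\ \ (i<m),\qquad H^1(\mathcal H^i)=H^1(\mathcal H^i\mathcal D^{-1})=0\ \ (i\ge m).$$
*Assume also that multiplication by $f$ induces a map*
$$\phi_f:G_m\otimes R\to(E_m/E'_m)\otimes R$$
*with non-zero kernel. Put $S:=T[x]$ and*
$$\mathfrak p:=\ker(S\to B),\qquad J:=\ker(S\to E[x]/fG_{>m}[x]).$$
*Then*

(1) *$B$ is Cohen-Macaulay, $\dim B=\dim S/\mathfrak p=n+1$, and $\deg\mathfrak p=\deg\mathcal D+\delta\deg\mathcal H$;*

(2) *$\operatorname{maxdeg}(\mathfrak p)\ge\operatorname{syz}(\phi_f)+\delta+m$;*

(3) *$J$ is $\mathfrak p$ with an embedded linear space, $\operatorname{reg}(J)=\delta+m+1$, and $\operatorname{depth}S/J\ge n$.*

*Proof.* (1) Apply (2.1), (2.2) and Riemann-Roch to
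$$0\to G[x](-\delta)\to E[x]\to B\to0.$$
The cokernel of $S/\mathfrak p\to B$ is a quotient of $(E/E')[x]$, so it has dimension at most $n$. Hence $S/\mathfrak p$ and $B$ have the same dimension and degree.

(2) Let $\mathfrak a:=\ker(S\to E'[x])$. Then $\mathfrak p/\mathfrak a=E'[x]\cap fG[x]$. This module is zero in weights less than $m$, and it is $f\ker\phi_f$ in weight $m$. Minimal generators of the $R$-module $\ker\phi_f$ therefore give minimal generators of $\mathfrak p/\mathfrak a$, and hence of $\mathfrak p$.

(3) The ideal $J/\mathfrak a=fG_{>m}[x]$ is the part of $\mathfrak p/\mathfrak a$ of weight greater than $m$. With $\mathfrak l:=T_+S$, this says that $J=\mathfrak p\cap(\mathfrak a+\mathfrak l^{m+1})$. The ideal $\mathfrak a+\mathfrak l^{m+1}$ is $\mathfrak l$-primary, $\mathfrak p\subset\mathfrak l$, and $J\ne\mathfrak p$ because $\ker\phi_f\ne0$.

The modules $E'$ and $G_{>m}$ have positive depth. Their first local cohomology modules, $E/E'$ and $G_m$, vanish in degrees greater than $m$. Their second local cohomology modules vanish in degrees at least $m$. So both have regularity at most $m+1$. Applying (2.1) to
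$$0\to G_{>m}[x](-\delta)\to E'[x]\to S/J\to0$$
gives the depth estimate and $\operatorname{reg}(J)\le\delta+m+1$. Equality holds because $J/\mathfrak a$ begins in degree $\delta+m+1$. $\square$

We next show that every matrix can be realized with $m=1$, and that the resulting prime has a Cohen-Macaulay double of the same small regularity.

**Theorem 2.4.** *Let $\phi$ be an $a\times b$ matrix of forms of degree $\delta$ in $R$. Assume that it has no zero row, and at most $s$ non-zero entries in each column, where $s\ge2$. Then there are a polynomial ring $S$, obtained from $R$ by adding at most $18sb$ variables, a prime $\mathfrak p\subset S$, and ideals $I,J$, such that*

(1) *$I$ is a Cohen-Macaulay double of $\mathfrak p$, and $\operatorname{reg}(I)=\delta+2$;*

(2) *$J$ is $\mathfrak p$ with an embedded linear space, $\operatorname{reg}(J)=\delta+2$, and $\operatorname{depth}S/J\ge n$;*

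(3) *$\deg\mathfrak p\le21\delta sb$, and $\operatorname{maxdeg}(\mathfrak p)\ge\operatorname{syz}(\phi)+\delta+1$ if $\ker\phi\neq0$;*

(4) *there is an exact sequence*
$$0\to S/\mathfrak p\to B\to(\operatorname{coker}\phi)(-1)\to0,$$
*where $B$ is Cohen-Macaulay of dimension $n+1$ and the new variables act as zero on $\operatorname{coker}\phi$.*

*Proof.* Write each column three times. This leaves the cokernel unchanged, and adds to the kernel a non-zero free summand generated by constant vectors. From now on $b$ denotes the new number of columns, and every row has at least three non-zero entries. We must add at most $6sb$ variables and obtain $\deg\mathfrak p\le7\delta sb$.

*Step 1: the curve.* Let $C\subset\mathbf P^1\times\mathbf P^1$ be a general member of $|\mathcal O(b,s)|$. It is smooth and irreducible of genus $g=(b-1)(s-1)$. Its first projection is separable of degree $s$.

Put $\mathcal M:=\mathcal O_C(b-1,0)$. The bundle $\mathcal O(-1,-s)$ has no cohomology, so
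$$H^0(\mathcal M)=H^0(\mathbf P^1,\mathcal O(b-1)),\qquad H^1(\mathcal M)=0.$$
Choose distinct fibres $C_1,\dots,C_b$ of the projection, each made of $s$ distinct points. There is a basis $v_1,\dots,v_b$ of $H^0(\mathcal M)$ such that $v_j$ vanishes on $C_i$ for $i\ne j$, and at no point of $C_j$.

To each non-zero entry $\phi_{\alpha j}$ attach a point $p_{\alpha j}\in C_j$, with different points for different entries. Let $Z$ be the set of these points, so that $|Z|\le sb$. Take any line bundle $\mathcal D$ of degree $2g+|Z|+s$, and put $\mathcal H:=\mathcal M\mathcal D$. Then
$$\deg\mathcal H=2g+|Z|+sb\le4sb,\qquad h^0(\mathcal H)=b+\deg\mathcal D\le3sb.\tag{2.3}$$
At the points of $C_j$, trivialize $\mathcal M$ by $v_j$ and $\mathcal D$ in any way.

Since $H^1(\mathcal D(-Z))=0$, there is an $f_0\in H^0(\mathcal D)\otimes R_\delta$ with $f_0(p_{\alpha j})=\phi_{\alpha j}$. It vanishes at only finitely many points, none of them in $Z$. As $\mathcal D(-Z)$ is base point free, there is a non-zero $\sigma\in H^0(\mathcal D(-Z))\subset H^0(\mathcal D)$ which vanishes at none of these points. Lemma 2.2 gives an $f$ such that $fG[x]$ is prime and $f(p_{\alpha j})=\phi_{\alpha j}$.

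*Step 2: the projection.* Define
$$\lambda:H^0(\mathcal H)\to k^a,\qquad\lambda(h)_\alpha:=\sum_{j\,:\,\phi_{\alpha j}\ne0}h(p_{\alpha j}).$$
The restriction $H^0(\mathcal H)\to k^Z$ is onto, and so $\lambda$ is onto. The vector $\lambda(fv_j)$ is the $j$-th column of $\phi$.

Put $W:=\ker\lambda$ and $W_0:=H^0(\mathcal H(-Z))\subset W$. If $p,p'\in Z$ belong to the same row, the image of $W$ in $k^Z$ contains the difference $1_p-1_{p'}$ of their characteristic functions. In particular $W$ has no base point in $Z$.

We use Castelnuovo's theorem [M, Theorem 6]: the map $H^0(\mathcal L)\otimes H^0(\mathcal N)\to H^0(\mathcal L\mathcal N)$ is onto if $\deg\mathcal L\ge2g+1$ and $\deg\mathcal N\ge2g$. We claim that
$$W\cdot H^0(\mathcal N)=H^0(\mathcal H\mathcal N)\quad\text{if }\deg\mathcal N\ge2g+|Z|,\qquad\text{and}\qquad W\cdot W=H^0(\mathcal H^2).\tag{2.4}$$
For the first equality, $W_0\cdot H^0(\mathcal N)=H^0(\mathcal H\mathcal N(-Z))$. Also $W\cdot H^0(\mathcal N)$ maps onto $k^Z$, because $H^0(\mathcal N)$ does and $W$ has no base point in $Z$.

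The second equality follows from three facts.

- $W_0\cdot W_0=H^0(\mathcal H^2(-2Z))$.
- $W_0\cdot W$ maps onto $\mathcal H^2(-Z)|_Z$. Indeed $\deg\mathcal H(-2Z)\ge2g$, so $W_0$ maps onto $\mathcal H(-Z)|_Z$.
- $W\cdot W$ maps onto $\mathcal H^2|_Z$. Indeed $(1_p-1_{p'})(1_p-1_{p''})=1_p$ for three distinct points of one row.

By (2.4), the subalgebra $E'$ of $E$ generated by $W$ agrees with $E$ in degrees at least two. Proposition 2.3 therefore applies with $m=1$ and $\phi_f=\phi$, for any polynomial ring $T$ mapping onto $E'$. This proves (2), (3) and (4). It remains to choose $T$ and to construct $I$.

*Step 3: the ribbon.* Choose two distinct points $q_j,q'_j$ in each $C_j$, and let $Y$ be the set of these $2b$ points. Define $\chi:Y\to k$ by $\chi(q_j)=1$ and $\chi(q'_j)=0$. Let $\epsilon^2=0$. For a line bundle $\mathcal N$ on $C$ and $i\in\mathbf Z$, put
$$\mathcal N^{[i]}:=\{h+\epsilon h'\in\mathcal N\oplus\epsilon\mathcal N\ :\ h'(y)=i\chi(y)h(y)\text{ for all }y\in Y\}.$$
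Then $\mathcal O_C^{[0]}=\mathcal O_C\oplus\epsilon\mathcal O_C(-Y)$ is the structure sheaf of a Cohen-Macaulay curve $\tilde C$. Each $\mathcal N^{[i]}$ is a line bundle on $\tilde C$: near $y\in Y$ it is generated by $1+i\chi(y)\epsilon$ times a generator of $\mathcal N$. We have $\mathcal N^{[i]}\otimes\mathcal L^{[j]}=(\mathcal N\mathcal L)^{[i+j]}$, and there are exact sequences
$$0\to\mathcal N(-Y)\xrightarrow{\ \epsilon\ }\mathcal N^{[i]}\to\mathcal N\to0.\tag{2.5}$$

The point of this choice is that
$$H^0(\mathcal M^{[1]})=H^1(\mathcal M^{[1]})=0.\tag{2.6}$$
Indeed, $\mathcal M^{[1]}$ is the kernel of a surjection $\mathcal M\oplus\mathcal M\to\mathcal M|_Y$. On global sections this map sends $(\sum c_jv_j,\sum c'_jv_j)$ to $(c'_j-c_j,\ c'_j)_j$, so it is bijective. Since $H^1(\mathcal M)=0$, (2.6) follows.

Put
$$\tilde E:=\bigoplus_iH^0\big((\mathcal H^i)^{[i]}\big),\qquad\tilde G:=\bigoplus_iH^0\big((\mathcal H^i\mathcal D^{-1})^{[i]}\big).$$
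These are the modules of sections of line bundles on $\tilde C$, with respect to the ample bundle $\mathcal H^{[1]}$. Note that $\deg\mathcal H(-Y)\ge2g+|Z|$. From (2.5) and (2.6) we obtain:

- $\tilde E_0=k$, and $\tilde G_i=0$ for $i\le1$;
- the maps $\tilde E_i\to E_i$ for $i\ge1$, and $\tilde G_i\to G_i$ for $i\ge2$, are onto;
- $H^1((\mathcal H^i)^{[i]})=H^1((\mathcal H^i\mathcal D^{-1})^{[i]})=0$ for $i\ge1$.

Let $\tilde W\subset\tilde E_1$ be the preimage of $W$. By (2.3), $\dim\tilde W\le6sb$. Take $T:=\operatorname{Sym}\tilde W$, and let $\tilde E'$ be its image in $\tilde E$.

For $i\ge2$, the space $\tilde E'_i$ maps onto $E'_i=E_i$. It also contains $\epsilon H^0(\mathcal H(-Y))\cdot W^{i-1}$, which is $\epsilon H^0(\mathcal H^i(-Y))$ by (2.4). Hence $\tilde E'_i=\tilde E_i$ for $i\ge2$. It follows that $\tilde E'$ has positive depth and regularity at most two. The module $\tilde G$ has depth two and regularity at most two.

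*Step 4: the ideal $I$.* Since $H^0(\mathcal D)\subset H^0(\mathcal D^{[0]})$, multiplication by $f$ maps $\tilde G[x]$ into $\tilde E[x]$, and it is injective. Its image lies in weights at least two, hence in $\tilde E'[x]$. Define $I\subset S=T[x]$ by the exact sequence
$$0\to\tilde G[x](-\delta)\xrightarrow{\ f\ }\tilde E'[x]\to S/I\to0.$$
By (2.1), $\operatorname{depth}S/I\ge n+1$ and $\operatorname{reg}(I)\le\delta+2$. The regularity equals $\delta+2$, because $f\tilde G[x]$ begins in that degree. By (2.2) and (2.5), $S/I$ has dimension $n+1$ and degree $2(\deg\mathcal D+\delta\deg\mathcal H)=2\deg\mathfrak p$. In particular it is Cohen-Macaulay.

Clearly $I\subset\mathfrak p$. Conversely, let $u\in\mathfrak p$. The image of $u^2$ in $E'[x]$ lies in $fG_{\ge2}[x]$, which is the image of $f\tilde G[x]$. The kernel of $\tilde E'[x]\to E'[x]$ has square zero, so $u^4\in I$. Thus $\sqrt I=\mathfrak p$. Comparing degrees shows that $(S/I)_{\mathfrak p}$ has length two. $\square$

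**Example 2.5.** Take $n=2$. Let $\phi$ be the $m\times(m+1)$ matrix with $\phi_{ii}=x_1$, $\phi_{i,i+1}=x_2$, and zeros elsewhere. Then $\operatorname{syz}(\phi)=m$, and $\operatorname{coker}\phi$ has finite length.

So $\mathfrak p$ defines an irreducible surface with $\operatorname{reg}(\mathfrak p)\ge m+2$. By (4), $\operatorname{depth}S/\mathfrak p=1$. Embedding one line in this surface brings the regularity down to $3$ and the depth up to at least $2$. This sharpens [CD, 1.3]. Doubling the surface also brings the regularity down to $3$, and makes it arithmetically Cohen-Macaulay. $\square$

If the regularity may depend on the size of the matrix, four new variables are enough.

**Theorem 2.6.** *Let $\phi$ be an $a\times b$ matrix of forms of degree $\delta$ in $R$, with non-zero kernel, and let $m\ge\max\{a,b\}$. Then there is a prime $\mathfrak p$ in $n+4$ variables with $\operatorname{maxdeg}(\mathfrak p)\ge\operatorname{syz}(\phi)+\delta+m$, together with*

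(1) *a Cohen-Macaulay double $I$ of $\mathfrak p$ with $\operatorname{reg}(I)\le2(\delta+m)+1$;*

(2) *an ideal $J$, which is $\mathfrak p$ with an embedded linear space, with $\operatorname{reg}(J)=\delta+m+1$.*

*Proof.* Adding zero rows, we may assume $a=m$. Put $e:=m+3$, and take
$$C:=\mathbf P^1,\qquad\mathcal H:=\mathcal O(e),\qquad\mathcal D:=\mathcal O(me-b+1).$$
We write sections as polynomials in $t$. Let $E'$ be the ring of the monomial curve $(1:t:t^{e-1}:t^e)$ in $\mathbf P^3$, and let $T$ be the coordinate ring of $\mathbf P^3$.

The space $E'_i$ is spanned by the $t^{\alpha(e-1)+l}$ with $0\le\alpha,l\le i$. Hence $E'_i=E_i$ for $i>m$. The exponents missing from $E'_m$ are the $\alpha(e-1)-1$ with $1\le\alpha\le m$. Moreover $G_i=0$ for $i<m$, and $G_m$ has the basis $1,t,\dots,t^{b-1}$. Put
$$f_0:=x_1^\delta\,t^{me-b+1}+\sum_{\alpha,j}\phi_{\alpha j}\,t^{\alpha(e-1)-j}.$$
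The exponents in the sum are distinct, positive, and smaller than $me-b+1$. By Lemma 2.2 with $\sigma=1$, the ideal $fG[x]$ is prime for $f=f_0+F$ with $F$ general. The coefficient of $t^{\alpha(e-1)-1}$ in $ft^{j-1}$ is $\phi_{\alpha j}$, so $\phi_f=\phi$. Proposition 2.3 now provides $\mathfrak p$ and $J$.

Let $G^{(2)}:=\bigoplus_iH^0(\mathcal H^i\mathcal D^{-2})$. It has depth two and regularity at most $2m+1$. It vanishes in degrees at most $m$, because $me<2(me-b+1)$. We may therefore define $I$ by
$$0\to G^{(2)}[x](-2\delta)\xrightarrow{\ f^2\ }E'[x]\to S/I\to0.$$
Then $\mathfrak p^2\subset I\subset\mathfrak p$. By (2.1) and (2.2), $S/I$ is Cohen-Macaulay of degree $2\deg\mathfrak p$, and $\operatorname{reg}(I)\le2(\delta+m)+1$. $\square$

*Proof of Theorems 1.2 and 1.4.* For Theorem 1.2, apply Theorem 2.4 to the matrix $\psi$ of Proposition 4.2, with $\delta=d-2$ and $s=2$. For Theorem 1.4, apply Theorem 2.6 to the matrix $\psi^\flat$ of the same proposition. $\square$

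## 3. Canonical modules and complete intersections

The syzygies of the transpose $\phi^t$ appear in the canonical module of $S/\mathfrak p$. Liaison carries them to the radical of a complete intersection.

**Proposition 3.1.** *In the situation of Theorem 2.4, let $c$ be the height of $\mathfrak p$, and assume that $\ker\phi^t\ne0$. Let $\mathfrak c$ be generated by $c$ general forms of degree $\delta+3$ in $I$. Then*

(1) *$\operatorname{Ext}^c_S(S/\mathfrak p,S)$ maps onto $(\ker\phi^t)(c+2)$, where $\ker\phi^t\subset R^a$;*

(2) *$\mathfrak c$ is a complete intersection, and $\sqrt{\mathfrak c}/\mathfrak c\simeq\operatorname{Ext}^c_S(S/\mathfrak p,S)(-c(\delta+3))$;*

(3) *$\operatorname{maxdeg}(\sqrt{\mathfrak c})\ge\operatorname{syz}(\phi^t)$.*

*Proof.* (1) Put $M:=\operatorname{coker}\phi$. As $B$ is Cohen-Macaulay, $\operatorname{Ext}^{c+1}_S(B,S)=0$. So Theorem 2.4 (4) gives a surjection onto $\operatorname{Ext}^{c+1}_S(M(-1),S)$. The ring $R$ is the quotient of $S$ by $c+1$ variables. Hence this last module is $\operatorname{Hom}_R(M,R)(c+2)=(\ker\phi^t)(c+2)$.

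(2) The ideal $I$ is generated in degrees at most $\delta+2$. Thus $I_{\delta+3}=S_1I_{\delta+2}$ defines an immersion of the complement of $V(I)$ in $\operatorname{Proj}S$. By Bertini's theorem, $V(\mathfrak c)$ is smooth of codimension $c$ away from $V(I)$. So $\mathfrak c$ is a complete intersection, and it is reduced at each minimal prime other than $\mathfrak p$.

The ideal $I_{\mathfrak p}$ has colength two in a regular local ring of dimension $c$, so it is generated by $c$ elements. Since the generators of $\mathfrak c$ are general, $\mathfrak c_{\mathfrak p}=I_{\mathfrak p}$. It follows that $(\mathfrak c:\mathfrak p)_{\mathfrak p}=\mathfrak pS_{\mathfrak p}$.

The ideals $\mathfrak c:\mathfrak p$ and $\sqrt{\mathfrak c}$ thus agree at every minimal prime of $\mathfrak c$. They have no other associated primes, so they are equal. Therefore
$$\sqrt{\mathfrak c}/\mathfrak c=\operatorname{Hom}_S(S/\mathfrak p,S/\mathfrak c)\simeq\operatorname{Ext}^c_S(S/\mathfrak p,S)(-c(\delta+3)).$$

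(3) By (1) and (2), $\sqrt{\mathfrak c}$ maps onto $(\ker\phi^t)(2-c(\delta+2))$, and $c(\delta+2)\ge2$. $\square$

*Proof of Theorem 1.5.* Let $\psi$ be as in Proposition 4.2, with $\delta=1$. Apply Proposition 3.1 to $\phi:=\psi^t$, with $s=8$. $\square$

## 4. Appendix

We construct sparse matrices with syzygies of high degree. As in [MM], they come from reversible rewriting rules in which each level calls the previous one. Here each level cubes a counter instead of squaring it.

A *system* consists of a finite set of states, a finite set of variables, and finitely many *rules* $\mathsf a\mu\sim\mathsf b\mu'$. In a rule, $\mathsf a\ne\mathsf b$ are states and $\mu,\mu'$ are monomials. A *word* is a state followed by a monomial. A *move* replaces $\mathsf a\mu\nu$ by $\mathsf b\mu'\nu$, or conversely, where $\nu$ is any monomial. Two words are *linked* if a sequence of moves joins them.

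Fix $q\ge2$. We define systems $\Gamma_r$ with distinguished states $\mathsf s_r,\mathsf f_r,\mathsf u_r,\mathsf v_r$. The system $\Gamma_0$ has two states, $\mathsf s_0=\mathsf u_0$ and $\mathsf f_0=\mathsf v_0$, and no variables or rules.

For $r\ge1$, write $\mathsf s',\mathsf f',\mathsf u',\mathsf v'$ for the distinguished states of $\Gamma_{r-1}$. We add to $\Gamma_{r-1}$:

- five new states $\mathsf s=\mathsf s_r$, $\mathsf f=\mathsf f_r$, $\mathsf u=\mathsf u_r$, $\mathsf v=\mathsf v_r$ and $\mathsf p$;
- three new variables $c_0,c_1,c_2$, called *counters*;
- four new variables $t_1,\dots,t_4$, called *markers*;
- the thirteen rules
$$\begin{array}{llll}
(1)&\mathsf s\sim\mathsf s't_1,&\mathsf f't_1\sim\mathsf p,&\mathsf u't_1\sim\mathsf v't_1c_0^{2q};\\
(2)&\mathsf pc_0\sim\mathsf s't_2,&\mathsf f't_2\sim\mathsf pc_1,&\mathsf u't_2\sim\mathsf ut_2,\quad\mathsf vt_2\sim\mathsf v't_2;\\
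(3)&\mathsf p\sim\mathsf s't_3,&\mathsf f't_3c_0\sim\mathsf pc_2,&\mathsf u't_3c_1^q\sim\mathsf v't_3c_0^q;\\
(4)&\mathsf f\sim\mathsf s't_4,&\mathsf f't_4\sim\mathsf p,&\mathsf u't_4\sim\mathsf v't_4c_0^qc_2^q.
\end{array}$$

Call a variable *foreign* to $\Gamma_r$ if it does not belong to $\Gamma_r$. For monomials $\mu,\mu'$ in foreign variables, let $\Gamma_r(\mu,\mu')$ be $\Gamma_r$ with the extra rule $\mathsf u_r\mu\sim\mathsf v_r\mu'$. Its words may contain any foreign variables. Put $e_r:=q^{3^r-1}$, so that $e_0=1$ and $e_r=q^2e_{r-1}^3$.

**Lemma 4.1.** *The following hold in $\Gamma_r(\mu,\mu')$.*

(a) *The words $\mathsf s_r\mu^{e_r}$ and $\mathsf f_r\mu'^{\,e_r}$ are linked through words in which every marker of $\Gamma_r$ has exponent at most one.*

(b) *Let two words with states in $\{\mathsf s_r,\mathsf f_r\}$ be linked, and assume that one of them contains only foreign variables. Then so does the other. If they have the same state, they are equal. If they are $\mathsf s_r\nu$ and $\mathsf f_r\nu'$, then $\nu'/\nu=(\mu'/\mu)^{e_r}$.*

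*Proof.* The case $r=0$ is clear. For $r\ge1$, put $e:=e_{r-1}$ and $\ell:=qe$, so that $e_r=e\ell^2$. Consider the four transformations
$$\mathsf s\to\mathsf pc_0^{2\ell},\qquad\mathsf pc_0\mu^e\to\mathsf pc_1\mu'^{\,e},\qquad\mathsf pc_1^\ell\to\mathsf pc_0^{\ell-1}c_2,\qquad\mathsf f\to\mathsf pc_0^\ell c_2^\ell.\tag{4.1}$$
In the presence of $t_i$, the last column of line $(i)$ supplies $\Gamma_{r-1}$ with an extra rule $\mathsf u'\mu_i\sim\mathsf v'\mu'_i$. For $i=1,2,3,4$, the pair $(\mu_i,\mu'_i)$ is respectively
$$(1,c_0^{2q}),\qquad(\mu,\mu'),\qquad(c_1^q,c_0^q),\qquad(1,c_0^qc_2^q).$$
For $i=2$ this goes through the states $\mathsf u,\mathsf v$ and the extra rule of $\Gamma_r(\mu,\mu')$.

(a) By induction, line $(i)$ carries out the $i$-th transformation of (4.1) on any multiple of its left-hand side. No marker acquires an exponent greater than one in the process.

Start from $\mathsf s\mu^{e\ell^2}$ and apply the first transformation. Then perform $\ell$ rounds. Each round applies the second transformation $\ell$ times and the third once. After $l$ rounds the counters are $c_0^{2\ell-l}c_2^l$, so each round is possible. We arrive at $\mathsf pc_0^\ell c_2^\ell\mu'^{\,e\ell^2}$. The inverse of the fourth transformation finishes the path.

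(b) Call a word *outer* if its state is $\mathsf s$, $\mathsf f$ or $\mathsf p$, and it contains no $t_i$ and no variable of $\Gamma_{r-1}$. A move from an outer word leads to $\mathsf s'$ or $\mathsf f'$, and introduces exactly one $t_i$. Until the next visit to $\mathsf s$, $\mathsf f$ or $\mathsf p$, this $t_i$ remains and no other $t_j$ appears.

A passage through $\mathsf u,\mathsf v$ can occur only if $i=2$. It either returns to the word it left, or has the effect of one move by $\mathsf u'\mu\sim\mathsf v'\mu'$. The stretch between the two visits is thus a sequence of moves in $\Gamma_{r-1}(\mu_i,\mu'_i)$. It is left from $\mathsf s'$ or $\mathsf f'$, by one of the first two rules of line $(i)$.

By induction, the next word with state $\mathsf s$, $\mathsf f$ or $\mathsf p$ is again outer. Either it equals the previous one, or the two are related by a transformation in (4.1) or its inverse. By this we mean that their states are those displayed, and the quotient of their monomials is that of the displayed monomials.

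Now let $\nu$ be a Laurent monomial in foreign variables, and put $\theta:=\mu'/\mu$. Consider those among the expressions
$$\mathsf s\nu,\qquad\mathsf f\nu\theta^{e\ell^2},\qquad\mathsf p\,c_0^ic_1^jc_2^l\,\nu\theta^{e(j+\ell l)}\quad(i,j,l\ge0,\ \ i+j+l=2\ell)$$
that are words. This set is stable under (4.1) and the inverses. For the second and third transformations this is immediate. A step from $\mathsf p$ to $\mathsf s$ requires $i\ge2\ell$, hence $(i,j,l)=(2\ell,0,0)$. A step from $\mathsf p$ to $\mathsf f$ requires $i,l\ge\ell$, hence $(i,j,l)=(\ell,0,\ell)$.

Every word with state $\mathsf s$ or $\mathsf f$ and only foreign variables belongs to such a set. This proves (b). $\square$

**Proposition 4.2.** *For all $r,\delta\ge1$ there are matrices $\psi$ and $\psi^\flat$ of forms of degree $\delta$ with $\operatorname{syz}(\psi)\ge(\delta+1)^{3^r}$ and $\operatorname{syz}(\psi^\flat)\ge(\delta+1)^{3^r}$, such that*

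(1) *$\psi$ involves $7r+2$ variables and has at most $150r$ rows and $150r$ columns; each column has one or two non-zero entries, and each row has between one and eight;*

(2) *$\psi^\flat$ involves $3r+2$ variables, and its size is bounded by a function of $r$ alone.*

*Proof.* Take $q:=\delta+1$ and $L:=qe_r=q^{3^r}$. Consider $\Gamma_r(1,w^q)$, where $w$ is a new variable. It has $7r+1$ variables, $5r+2$ states and $13r+1$ rules. Each state occurs in at most eight rules. By Lemma 4.1:

$(*)$ the words with state $\mathsf s_r$ or $\mathsf f_r$ that are linked to the word $\mathsf s_r$ are exactly $\mathsf s_r$ and $\mathsf f_rw^L$.

For $\psi^\flat$ we first absorb the markers into the states. A new state is an old state followed by a squarefree monomial in the markers. The new rules are those multiples of the old rules, by monomials in the markers, whose two sides are both squarefree in the markers. Sequences of moves in the new system are exactly the old sequences in which all marker exponents stay at most one. So $(*)$ persists, by Lemma 4.1 (a). Only $3r+1$ variables remain, and the numbers of states and rules are bounded in terms of $r$.

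In both cases we now subdivide the rules. Every monomial in a rule has degree at most $2q+1\le5\delta$. Given a rule $\mathsf a\mu\sim\mathsf b\mu'$, write $\mu=\mu_1\cdots\mu_5$ and $\mu'=\mu'_1\cdots\mu'_5$, with factors of degree at most $\delta$. Replace the rule by a chain of ten rules through nine new states:
$$\mathsf a\mu_1\sim\mathsf n_1,\ \ \mathsf n_1\mu_2\sim\mathsf n_2,\ \dots,\ \mathsf n_4\mu_5\sim\mathsf n_5,\ \ \mathsf n_5\sim\mathsf n_6\mu'_1,\ \dots,\ \mathsf n_9\sim\mathsf b\mu'_5.$$
A passage through the chain either returns to the word it left, or has the effect of the old rule. So $(*)$ still holds.

Let $z$ be one more variable. Form the matrix whose rows are indexed by the states, with one column
$$z^{\delta-\deg\mu}\mu\,\mathbf e_{\mathsf a}-z^{\delta-\deg\mu'}\mu'\,\mathbf e_{\mathsf b}$$
for each rule $\mathsf a\mu\sim\mathsf b\mu'$, and with two last columns $z^\delta\mathbf e_{\mathsf s_r}$ and $z^\delta\mathbf e_{\mathsf f_r}$. This is $\psi$, respectively $\psi^\flat$. The matrix $\psi$ has $122r+11$ rows and $130r+12$ columns, so (1) and (2) hold.

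Set $z=1$ and identify a word $\mathsf a\nu$ with $\nu\mathbf e_{\mathsf a}$. The submodule $U$ generated by the columns of the rules is then the $k$-span of the differences of linked words. By $(*)$, $U$ contains $\mathbf e_{\mathsf s_r}-w^L\mathbf e_{\mathsf f_r}$. Homogenizing this relation gives a syzygy whose next-to-last coordinate is a power of $z$.

Hence some minimal homogeneous syzygy has last two coordinates $g,g'$ such that $g|_{z=1}$ has a non-zero constant term. For $z=1$ we have $g\,\mathbf e_{\mathsf s_r}+g'\,\mathbf e_{\mathsf f_r}\in U$. The linear form that adds up the coefficients of all words linked to $\mathsf s_r$ vanishes on $U$. By $(*)$, the coefficient of $w^L$ in $g'|_{z=1}$ is therefore the opposite of the constant term of $g|_{z=1}$. It is not zero, so $\deg g'\ge L$. $\square$
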